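# Harbourne–Huneke containments: all exponents for general points, and counterexamples for special points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be the ideal of any number of general points in $\mathbb P^N$, in any characteristic. We prove that $I^{(m)}\subseteq\mathfrak m^{m-r}I^r$ whenever $m\ge Nr-N+1$, on one Zariski open set of configurations. This gives both Harbourne–Huneke containments for every $r\ge1$. Generality is essential. In characteristic zero we construct, for every $N\ge2$ and $r_0$, a finite set with $I^{(Nr-N+1)}\not\subseteq I^r$ for all $2\le r\le r_0$. In positive characteristic we disprove the stable form of the second Harbourne–Huneke containment.

## 1. Introduction

Let $K$ be an algebraically closed field, $N\ge2$, $R=K[x_0,\dots,x_N]$ and $\mathfrak m=(x_0,\dots,x_N)$. For the ideal $I$ of a set of $s$ points in $\mathbb P^N$, Harbourne and Huneke [HH] proposed the containments

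$$I^{(Nr)}\subseteq \mathfrak m^{r(N-1)}I^r,\tag{1}$$

$$I^{(Nr-N+1)}\subseteq \mathfrak m^{(r-1)(N-1)}I^r.\tag{2}$$

The second refines Harbourne's containment

$$I^{(Nr-N+1)}\subseteq I^r.\tag{3}$$

### Previous results

The main theorem of Bisui, Grifo, Hà and Nguyễn [BGHN] concerns general points, $N\ge3$, and $r$ beyond a threshold $r(s,N)$. It gives (1) when $s\ge4^N$, and (2) when $\operatorname{char}K=0$ and $s\ge\binom{N^2+N}{N}$. Chudnovsky's inequality follows for these configurations. The best results now available are the following.

* Bisui and Nguyễn [BN] removed the restrictions on $s$, still for $r\gg0$.
* Chudnovsky's and Demailly's inequalities hold for all finite sets, by Hà–Sivakumar [HaS] and Pokora–Szemberg [PS].
* Malara [M] proved (1) for all $r$ and any number of general points. He asks whether (2) can also be obtained for all $r$ in higher dimensions [M, §7.3]. For $N=2$ see [BH, HH, BCH]. For $N=3$ in characteristic zero, (2) is due to Dumnicki [D].
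* Bisui, Hà and Mahato [BHM] proved (3) for every $I$ and all $r$ beyond a threshold depending on $I$. In characteristic zero they also proved $I^{(Nr)}\subseteq\mathfrak m^rI^r$.
* Containment (3) can fail. In characteristic zero, the counterexamples for points that I know of all have $N=r=2$; see [DST] and [SS, Remark 4.7]. In positive characteristic there are counterexamples with $r$ arbitrarily large, the ideal varying with $r$ [HS].

### New results

**Theorem A.** *Let $K$ have any characteristic, and let $N\ge2$ and $s\ge1$. There is a dense open subset of $(\mathbb P^N)^s$ on which the ideal $I$ of the $s$ points satisfies*
$$I^{(m)}\subseteq\mathfrak m^{\,m-r}I^r\qquad\text{for all } r\ge1\text{ and all } m\ge Nr-N+1.$$

Taking $m=Nr-N+1$ gives (2), and hence (3), for all $r$. This answers Malara's question. Taking $m=Nr$ recovers his theorem. Thus the main theorem of [BGHN] holds with $r(s,N)=1$ and with no hypothesis on $s$ or on the characteristic. The exponent $m-r$ cannot be raised in general, as $s=1$ shows.

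**Theorem B.** *Let $\operatorname{char}K=0$. For all $N\ge2$ and $r_0\ge2$ there is a finite set of points in $\mathbb P^N$ whose ideal satisfies*
$$I^{(Nr-N+1)}\not\subseteq I^r\qquad\text{for every } 2\le r\le r_0.$$

So Harbourne's containment fails over $\mathbb C$ for every pair $N,r\ge2$. Section 4 of [BGHN] asks whether the thresholds in the stable conjectures can depend only on the ring. Theorem B shows that they cannot, for (2) or for (3).

**Theorem C.** *Let $\operatorname{char}K=p>0$ and suppose that $N$ is not a power of $p$. Let $q\ge N$ be a power of $p$, and let $I$ be the ideal of all but one of the $\mathbb F_q$-points of $\mathbb P^N$. Then (2) fails for infinitely many $r$.*

This disproves [BGHN, Conjecture 1.2(2)] in every positive characteristic. The configurations are those of [HS, DHNSST]. What is new is that a fixed one violates (2) infinitely often.

For arbitrary sets of points, we do not settle (1), nor the stable form of (2) in characteristic zero.

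### Method

The usual approach compares the initial degree $\alpha(I^{(m)})$ with the regularity of $I$. We instead compare it with the degrees of the generators. We construct integers $g(N,d)$ with two properties, apart from one exception in the plane:

* at most $g(N,d)$ general points have an ideal generated in degrees $\le d$;
* more than $g(N,d)$ general points satisfy $\alpha(I^{(m)})\ge m+d\lceil m/N\rceil$ for all $m\ge2$.

Both properties obey the same Pascal recursion, obtained by specializing points to a hyperplane (the Horace method). Hyperplane specialization and Cremona transformations were used for related bounds in [D, BN].

We use two standard results on the ideal $I$ of a finite set of points in $\mathbb P^N$.

* **(F1)** $I^{(j(m+N-1))}\subseteq (I^{(m)})^j$ for all $j,m\ge1$ [ELS; HoH, Theorem 1.1].
* **(F2)** $\operatorname{reg}I^r\le r\operatorname{reg}I$ [GGP, Theorem 1.1]. Hence $I^r$ and its saturation $I^{(r)}$ agree in degrees $\ge r\operatorname{reg}I$.

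Recall also that $\operatorname{reg}I\le d+1$ if and only if the points impose independent conditions on forms of degree $d$.

## 2. Tools

For a nonzero form $F$ and a point $P$, put
$$\deg_PF=\deg F-\operatorname{mult}_PF\ \ge 0.$$
This is the degree in $t$ of $F(x+tP)$. It is additive on products. At a coordinate point it is the degree of $F$ in the corresponding variable.

An integer vector $(\delta;e_1,\dots,e_s)$ is *realized* at $(P_1,\dots,P_s)$ if some nonzero form $F$ of degree $\delta$ has $\deg_{P_i}F\le e_i$ for all $i$. It is *effective* if it is realized at every tuple. An effective vector has nonnegative entries. We write $e^{\times s}$ for $e$ repeated $s$ times.

Being realized is a rank condition, so it defines a closed, projectively invariant set of tuples. Consequently effectivity persists under field extension, and a vector realized at a general tuple is effective. Whenever a proof chooses general points, the degrees involved are bounded in advance, so only finitely many open conditions are imposed.

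Let $a_{N,s}(m)$ be the least $\delta$ for which $(\delta;(\delta-m)^{\times s})$ is effective in $\mathbb P^N$. It is nondecreasing in $s$. It equals $\alpha(I^{(m)})$ on a dense open set that depends on $m$.

**Lemma 2.1 (Cremona transformation).** *Let $(\delta;e_1,\dots,e_s)$ be effective in $\mathbb P^N$. Let $A$ be a set of $N+1$ indices and put $\kappa=\sum_{i\in A}e_i-2\delta$. Adding $\kappa$ to $\delta$ and to every $e_i$ with $i\notin A$ gives an effective vector.*

*Proof.* It suffices to treat tuples in which the points indexed by $A$ are the coordinate points and the others have no zero coordinate. Index the variables by $A$. Invert the coordinates of the points outside $A$, and let $F$ realize the given vector at the resulting tuple. Then
$$F^*=\Big(\prod_{i\in A}x_i^{e_i}\Big)F(1/x)$$
is a nonzero form of degree $\delta+\kappa$, and its degree in $x_i$ is at most $e_i$. Inversion is an automorphism of the torus, so $\operatorname{mult}_{P_i}F^*\ge\delta-e_i$ for $i\notin A$. ∎

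**Corollary 2.2.**

(a) *If $(\delta;e^{\times(N+2)})$ is effective in $\mathbb P^N$, then $2\delta\le(N+2)e$.*

(b) *If $(m+e;e^{\times(N+4)})$ is effective in $\mathbb P^N$, then $(2N-1)e\ge4m$. If $N=4$, then also $13e\ge8m$.*

(c) *If $(m+f;f^{\times6},e)$ is effective in $\mathbb P^3$, then $e+6f\ge6m$.*

*Proof.* (a) One transformation produces the entry $(N+2)e-2\delta$.

(b) Put $\delta=m+e$ and $\kappa=(N-1)e-2m$. One transformation gives
$$(\delta+\kappa;\ e^{\times(N+1)},(e+\kappa)^{\times3}).$$
Transform again with a set $A$ containing the last three indices. The shift is $2\kappa$, and we obtain
$$(\delta+3\kappa;\ e^{\times(N-2)},(e+2\kappa)^{\times3},(e+\kappa)^{\times3}).$$
Hence $e+2\kappa\ge0$, which is the first inequality. If $N=4$, transform once more using the three entries $e+2\kappa$ and two of the entries $e+\kappa$. The shift is $3\kappa$, so $e+4\kappa=13e-8m\ge0$.

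(c) Use successively $A=\{1,2,3,4\}$, $\{3,4,5,6\}$ and $\{1,2,5,6\}$. Each shift equals $2f-2m$, so the last entry becomes $e+6f-6m$. ∎

**Lemma 2.3.** *Let $e\ge1$. If $(\delta;e^{\times16})$ is effective in $\mathbb P^4$, then $\delta\le2e$. If $(\delta;e^{\times11})$ is effective in $\mathbb P^3$, then $\delta<2e$.*

*Proof.* The quadrics $q_i=x_i(x_i-x_0)$, $1\le i\le n$, define a reduced complete intersection of $2^n$ points in $\mathbb P^n$. Its symbolic and ordinary powers coincide. So a form $F$ realizing $(\delta;e^{\times 2^n})$ at these points has $\delta\ge2(\delta-e)$, that is, $\delta\le 2e$. If equality holds, then $F=\Phi(q_1,\dots,q_n)$ for a form $\Phi$ of degree $e$.

For $n=3$, add the points $(1:c:0:0)$, $(1:0:c:0)$ and $(1:0:0:c)$, where $c\ne0,1$. At the first of these, $q_1$ is nonzero and $q_2/q_1,\ q_3/q_1$ are part of a regular system of parameters. Multiplicity at least $e$ there forces $\Phi$ not to involve its first variable. The other two points exclude the other two variables, so equality is impossible. ∎

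The next proof is a variant of the specialization to infinitely near points used by Harbourne [H].

**Lemma 2.4.** *Let $\rho$ be an integer with $2\le\rho\le s$ and $\rho^2<9s$. Then $a_{2,s}(m)>\rho m/3$ for all $m\ge1$.*

*Proof.* Suppose that $\delta=a_{2,s}(m)\le\rho m/3$. Choose a smooth cubic $C$ and a point $P\in C$ with $\mathcal O_C(\delta)\not\cong\mathcal O_C(3\delta P)$. This excludes only finitely many points of $C$.

Let $c$ be an affine equation of $C$. Choose $x$ so that $x,c$ are local parameters at $P$, and put $y=c-x^\rho$. Then $\widehat{\mathcal O}_P=K[[x,y]]$. Let $v_w$ be the monomial valuation with $v_w(x)=1$ and $v_w(y)=w$.

Take distinct $\lambda_1,\dots,\lambda_s\in K$ and consider the $K[[t]]$-points $(x,y)=(\lambda_it,0)$. Some nonzero form $F_t$ of degree $\delta$ over $K((t))$ has multiplicity at least $m$ at all of them. Scale it so that its coefficients lie in $K[[t]]$ and $F=F_t|_{t=0}$ is nonzero.

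In $K[[t,x,y]]$ we have $F_t\in(x-\lambda_it,y)^m$ for each $i$. Thus, for $j<m$, the coefficient of $y^j$ in $F_t$ is divisible by $\prod_i(x-\lambda_it)^{m-j}$. Setting $t=0$ gives $v_s(F)\ge sm$.

Write $F=c^\mu G$ with $c\nmid G$. Since $v_s(c)=\rho$, we have $v_s(G)\ge sm-\mu\rho$. On $C$ we have $y=-x^\rho$. Bézout's theorem therefore gives
$$3\delta-9\mu\ \ge\ (G\cdot C)_P\ \ge\ v_\rho(G)\ \ge\ \frac\rho s\,v_s(G)\ \ge\ \rho m-\mu\frac{\rho^2}{s}\ \ge\ 3\delta-\mu\frac{\rho^2}{s}.$$
As $\rho^2<9s$, this forces $\mu=0$ and $(F\cdot C)_P=3\delta$. Then $F$ cuts out the divisor $3\delta P$ on $C$, contrary to the choice of $P$. ∎

**Lemma 2.5.** *Let $\Lambda\subset\mathbb P^N$ be a proper linear subspace, and let $\pi$ be the projection from $\Lambda$. Suppose that a nonzero form $G$ has $\deg_{P_i}G\le f$ at points $P_i\in\Lambda$, and $\deg_{Q_j}G\le e$ at points $Q_j\notin\Lambda$. Then $\deg G=\delta_1+\delta_2$, where $(\delta_1;f,\dots,f)$ is realized at the $P_i$ in $\Lambda$, and $(\delta_2;e,\dots,e)$ is realized at the $\pi(Q_j)$.*

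*Proof.* Choose coordinates $(x,y)$ with $\Lambda=\{y=0\}$. Let $G^*$ be the part of $G$ of highest degree in $x$, and let $(\delta_1,\delta_2)$ be its bidegree. It is the limit of $\tau^{\delta_1}G(x/\tau,y)$ as $\tau\to0$.

Under these coordinate changes the $P_i$ stay fixed, while $Q_j=(x_j,y_j)$ moves to $(\tau x_j,y_j)$. By closedness, $\deg_{P_i}G^*\le f$ and $\deg_{(0,y_j)}G^*\le e$. Substituting general constants for $y$, respectively for $x$, in $G^*$ gives the two required forms. ∎

The last lemma replaces infinitely many open conditions by one. Compare [M, Proposition 4.1].

**Lemma 2.6.** *Suppose that $\varphi(m)\le a_{N,s}(m)$ for all $m$, and that*
$$\limsup\varphi(m)/m<\liminf a_{N,s}(m)/m.$$
*Then on a single dense open subset of $(\mathbb P^N)^s$ we have $\alpha(I^{(m)})\ge\varphi(m)$ for all $m$.*

*Proof.* Choose $c$ strictly between the two limits. Choose $m_0$ with $a_{N,s}(m_0)\ge c(m_0+N-1)$. On the open set where $\alpha(I^{(m_0)})=a_{N,s}(m_0)$, (F1) gives
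$$(m_0+N-1)\,\alpha(I^{(m)})\ \ge\ \alpha\big(I^{(m(m_0+N-1))}\big)\ \ge\ m\,\alpha(I^{(m_0)}).$$
So $\alpha(I^{(m)})\ge cm$ there, for every $m$. Only finitely many $m$ have $\varphi(m)>cm$, and each of them imposes one further open condition. ∎

## 3. Degrees of generators

For $N,d\ge2$ define
$$g(2,d)=\Big\lfloor\frac{d(d+2)}2\Big\rfloor,\qquad g(N,2)=\Big\lfloor\frac{(N+2)^2}4\Big\rfloor,\qquad g(3,3)=14,$$
and in all remaining cases
$$g(N,d)=g(N-1,d)+g(N,d-1).$$

Call a finite set *$d$-small* if it imposes independent conditions on forms of degree $d$ and its ideal satisfies $I_{d+1}=R_1I_d$. This is an open condition. It implies that $\operatorname{reg}I\le d+1$ and that $I$ is generated in degrees $\le d$.

**Proposition 3.1.** *A general set of $s\le g(N,d)$ points in $\mathbb P^N$ is $d$-small.*

*Proof.* Removing a point $P$ from a $d$-small set leaves a $d$-small set. Indeed, $I_d$ grows by one form $F$ with $F(P)\ne0$, and $I_{d+1}$ grows by $\ell F$ for any linear form $\ell$ with $\ell(P)\neq0$. So it suffices to find one $d$-small set of $g(N,d)$ points.

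*Initial values.* We use the classical lifting of monomial ideals [GGR]. Let $J\subset K[x_1,\dots,x_N]$ be a monomial ideal generated in degree $d$ and containing every monomial of degree $d+1$. Choose distinct $c_0,c_1,\ldots\in K$. Let $I$ be the ideal of the points $(1:c_{a_1}:\dots:c_{a_N})$ with $x^a\notin J$.

For $x^b\in J$, the form $\prod_i\prod_{j<b_i}(x_i-c_jx_0)$ lies in $I$. So $(I,x_0)\supseteq(J,x_0)$. Both ideals have colength equal to the number of points, hence they are equal. Since $x_0$ is a nonzerodivisor on $R/I$, the set is $d$-small.

The following ideals $J$ have the required properties and have colength $g(N,d)$.

* For $N=2$: the ideal generated by $x_2^d$ and the monomials $x_1^{d-j}x_2^j$ with $j$ even.
* For $d=2$: the ideal $(x_1,\dots,x_a)^2+(x_{a+1},\dots,x_N)^2$, where $a=\lfloor N/2\rfloor$.
* For $N=d=3$: the ideal $(x_1^3,\,x_2^3,\,x_3^3,\,x_1^2x_2,\,x_2^2x_3,\,x_3^2x_1)$.

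*Recursion.* Let $Z'$ be a $d$-small subset of a hyperplane $H$. Let $Z''\subset\mathbb P^N$ be $(d-1)$-small and disjoint from $H$. For $j\ge d$ we have $H^1(\mathcal I_{Z''}(j-1))=0$, so the sequence
$$0\to (I_{Z''})_{j-1}\to(I_{Z'\cup Z''})_j\to(I_{Z'\subset H})_j\to0$$
is exact. A dimension count at $j=d$ shows that $Z'\cup Z''$ imposes independent conditions in degree $d$. Comparing $j=d$ with $j=d+1$ gives $I_{d+1}=R_1I_d$ for its ideal. ∎

## 4. Initial degrees of symbolic powers

For $r\ge1$ put
$$\eta_{N,s}(r)=\min\{\,a_{N,s}(m)-m\ :\ m\ge2,\ m>N(r-1)\,\}.$$
Call the pair $(N,s)$ *$d$-large* if
$$\eta_{N,s}(r)\ge dr\ \text{ for all } r\ge1,\qquad\text{and}\qquad\liminf_{r\to\infty}\eta_{N,s}(r)/r>d.$$
This property persists when $s$ increases.

**Proposition 4.1.** *Let $N,d\ge2$. If $N+d\ge6$, then $(N,g(N,d))$ is $d$-large. Moreover $(2,6)$ and $(3,7)$ are $2$-large, and $(2,8)$ is $3$-large.*

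*Proof.*

**Step 1: cases that follow from a linear bound.** Suppose that $a_{N,s}(m)-m>cm$ for all $m\geq 1$, where
$$cN>d,\qquad c(N+1)\ge2d-1,\qquad 2c\ge d-1.$$
Then $(N,s)$ is $d$-large. Indeed, $\eta_{N,s}(1)>2c\geq d-1$. For $r\ge2$,
$$\eta_{N,s}(r)>c(N+1)+cN(r-2)\ge dr-1,$$
and the lower limit of $\eta_{N,s}(r)/r$ is at least $cN$.

By Corollary 2.2(b), this applies with $d=2$ to the pairs $(2,6)$, $(3,7)$ and $(4,8)$, with $c=5/4$, $3/4$ and $3/5$ respectively. Note that $8\le g(4,2)$.

For $N=2$ and $d\ge3$, apply Lemma 2.4 with $\rho=2d+2$. It gives $c=(2d-1)/3$, which satisfies the three inequalities. The hypotheses $\rho\le s$ and $\rho^2<9s$ hold for $d=3$, $s=8$. They also hold for $d\ge4$, $s=g(2,d)$, because $s\ge((d+1)^2-2)/2$ and $(d+1)^2>18$.

**Step 2: specialization to a hyperplane.** Steps 3–5 use the following setup. Let $N\ge3$ and fix $r$. Put $e=\eta_{N,s+s'}(r)$, and let $m$ attain this minimum.

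Choose $s$ general points on a hyperplane $H=\{L=0\}$, and $s'$ points off $H$. Some nonzero form $F$ of degree $m+e$ has $\deg_PF\le e$ at all these points. Write $F=L^\mu G$ with $L\nmid G$. At the chosen points,
$$\deg G=m+e-\mu,\qquad \deg_PG\le e\ \ (P\in H),\qquad\deg_PG\le e-\mu\ \ (P\notin H).\tag{4}$$

Suppose that $\mu<r$. Then $m-\mu\ge2$ and $m-\mu>(N-1)(r-1)$. The nonzero form $G|_H$ has multiplicity at least $m-\mu$ at $s$ general points of $H$. We conclude:
$$\text{either}\quad e\ge\eta_{N-1,s}(r),\quad\text{or}\quad\mu\ge r.\tag{5}$$

**Step 3: the recursion.** Take the $s'$ points general. Since $G$ has multiplicity at least $m$ at them, $e-\mu\ge\eta_{N,s'}(r)$. By (5),
$$\eta_{N,s+s'}(r)\ge\min\{\eta_{N-1,s}(r),\ \eta_{N,s'}(r)+r\}.$$
So if $(N-1,s)$ is $d$-large and $(N,s')$ is $(d-1)$-large, then $(N,s+s')$ is $d$-large.

The recursion defining $g(N,d)$ is used only when $N+d\ge7$, so both of its terms have index sum at least $6$. By Step 1 and induction, it remains to treat the case $N=d=3$ and the cases $d=2$, $N\ge5$.

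**Step 4: $(3,14)$ is $3$-large.** Take $s=8$ and $s'=6$. By projective invariance, we may assume that the six points off $H$, together with one of the points on $H$, are general in $\mathbb P^3$.

Since $(2,8)$ is $3$-large, (5) leaves only the case $\mu\ge r$. By (4), the vector $(m+e-\mu;(e-\mu)^{\times6},e)$ is effective. Corollary 2.2(c) gives
$$7e\ge6m+6\mu\ge6m+6r.$$
For $r=1$ we get $7e\ge18$, so $e\ge3$. For $r\ge2$ we get $e\ge(24r-12)/7>3r-1$. The slope $24/7$ exceeds $3$, as required.

**Step 5: $d=2$, $N\ge5$ and $r\ge2$.** Put
$$s_4=8,\quad s_5=12,\quad s_6=16,\quad s_N=5N-15\ \ (N\ge7).$$
Then $s_N\le g(N,2)$. For $N\ge7$ this follows from $(N-8)^2\ge0$. We show by induction on $N\ge4$ that $\eta_{N,s_N}(r)\ge2r$ for $r\ge2$, and that $\liminf\eta_{N,s_N}(r)/r>2$. Step 1 covers $N=4$.

Let $l=2$ if $5\le N\le7$, and $l=3$ if $N\ge8$. Then $s_N=s_{N-1}+l+2$. In Step 2 take $s=s_{N-1}$. Place the other $l+2$ points in linearly general position in an $l$-plane $\Lambda\not\subset H$. All such tuples in $\Lambda$ are projectively equivalent, so they are general in $\Lambda$. Projection from $\Lambda$ sends the general points of $H$ to general points of $\mathbb P^{N-l-1}$.

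By (5) and induction, we may assume $\mu\ge r$. In particular $e\geq\mu>0$. By (4) and Lemma 2.5,
$$m+e-\mu=\delta_1+\delta_2,$$
where $(\delta_1;(e-\mu)^{\times(l+2)})$ is effective in $\mathbb P^l$ and $(\delta_2;e^{\times s_{N-1}})$ is effective in $\mathbb P^{N-l-1}$. Corollary 2.2(a) gives $2\delta_1\le(l+2)(e-\mu)$. Hence
$$N(r-1)+1\ \le\ m\ \le\ \frac l2(e-r)+\delta_2.\tag{6}$$

We bound $\delta_2$ in four cases.

* **$N=5$.** Lemma 2.4 with $\rho=s=8$ gives $\delta_2\le8e/5$. Then (6) gives $e\ge(30r-20)/13$.
* **$N=6$.** Lemma 2.3 gives $\delta_2<2e$. Then (6) gives $e>(7r-5)/3$.
* **$N=7$.** Lemma 2.3 gives $\delta_2\le2e$. Then (6) gives $e\ge(8r-6)/3$.
* **$N\ge8$.** If $\delta_2-e>(N-4)(r-1)$, then $e\ge\eta_{N-4,s_{N-4}}(r)$, and induction applies. Otherwise (6) gives $e\ge(11r-6)/5$.

Each of the four explicit bounds implies $e>2r-1$ for $r\ge2$, and each has slope greater than $2$. This completes the induction.

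**Step 6: $d=2$ and $r=1$.** Split the standard basis vectors $\epsilon_0,\dots,\epsilon_N$ into two groups whose sizes differ by at most one. Take the points $\epsilon_i$, together with the points $\epsilon_i+\epsilon_j$ for $i<j$ in the same group. There are exactly $g(N,2)$ of them.

Suppose that $\deg_PF\le1$ at all these points. The points $\epsilon_i$ force every monomial of $F$ to be squarefree. The coefficient of $t^2$ in $F(x+t(\epsilon_i+\epsilon_j))$ is then $\partial_i\partial_jF$. So no monomial of $F$ contains two variables from the same group, and $\deg F\le2$.

Thus $(m+1;1^{\times g(N,2)})$ is not effective for any $m\ge2$. This says that $\eta_{N,g(N,2)}(1)\ge2$. ∎

## 5. Proof of Theorem A

The case $m=1$ is trivial. Let $m\ge2$ and $m>N(r-1)$, so that $m\ge r$. Let $F\in I^{(m)}$ be a nonzero form of degree $D$.

**The main case: $s\ge N+1$ and $(N,s)\ne(2,4),(2,5)$.** Let $d\ge2$ be least with $s\le g(N,d)$. By Proposition 3.1, for general points $I$ is generated in degrees $\le d$ and $\operatorname{reg}I\le d+1$.

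We claim that, on one dense open set,
$$\alpha(I^{(m)})\ge m+(d-1)\lceil m/N\rceil\qquad\text{for all } m\ge2.\tag{7}$$

If $d=2$, take $N+1$ of the points as coordinate points. Then $F$ has degree at most $D-m$ in each variable. So $D\le(N+1)(D-m)$, which gives (7).

If $d\ge3$, then $s>g(N,d-1)$. We have $g(2,2)=4$, $g(2,3)=7$ and $g(3,2)=6$, and the pair $(2,5)$ is excluded. So Proposition 4.1 shows that $(N,s)$ is $(d-1)$-large. Since $a_{N,s}(m)\ge m+\eta_{N,s}(\lceil m/N\rceil)$ for $m\geq2$, Lemma 2.6 gives (7).

As $\lceil m/N\rceil\ge r$, (7) yields
$$D\ge rd+(m-r).\tag{8}$$
The ideal $I^r$ is generated in degrees $\le rd$. So it suffices to prove $F\in I^r$, and by (F2) it suffices to prove $D\ge r\operatorname{reg}I$.

If $m\ge2r$, this follows from (8). The only other possibility is $N=2$, $m=2r-1$ and $r\ge2$. There are two subcases.

* If $s\le\binom{d+1}2$, then general points have $\operatorname{reg}I\le d$, and (8) again suffices.
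* If $s>\binom{d+1}2$, then $d\ge3$, because $s\ne4$. The integer $\rho=2d+1$ satisfies $\rho\le s$ and $\rho^2=8\binom{d+1}2+1<9s$. By Lemma 2.4,
$$a_{2,s}(2r-1)>\frac{(2d+1)(2r-1)}3\ge r(d+1)-1\qquad(r\ge2).$$
Also $(d+1)/2<(2d+1)/3$. So Lemma 2.6 gives one dense open set on which $\alpha(I^{(2r-1)})\ge r(d+1)$ for all $r\ge2$, as required.

**Four or five points in the plane.** Four general points are a complete intersection, so $I^{(m)}=I^m\subseteq\mathfrak m^{m-r}I^r$.

Five general points lie on a smooth conic $C$ and have $\operatorname{reg}I=3$. If $D\le2m$, repeated use of Bézout's theorem shows that $F$ is a scalar multiple of $C^m$, which lies in $I^m$. Otherwise $D\ge2m+1\ge3r+(m-r)$. Then (F2) gives $F\in I^r$, and hence $F\in\mathfrak m^{m-r}I^r$.

**At most $N$ points.** Take the points to be the first $s$ coordinate points. All the ideals involved are then monomial, so we may assume that $F=uw$, with $u$ a monomial in $x_0,\dots,x_{s-1}$ and $w$ a monomial of degree $b$ in $x_s,\dots,x_N$. The latter variables lie in $I$.

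If $b\ge r$, then $F\in\mathfrak m^{D-r}I^r$, and $D\ge m$.

If $b<r$, then $s\ge2$ and $u\in J^{(m-b)}$, where $J$ is the ideal of the coordinate points of $\mathbb P^{s-1}$. Moreover $m-b>(s-1)(r-b-1)$. For $s\ge3$ the main case applies to $J$, because all sets of $s$ independent points in $\mathbb P^{s-1}$ are projectively equivalent. For $s=2$ the ideal $J$ is principal. In both cases $u\in\mathfrak m^{m-r}J^{r-b}$. Hence $F\in\mathfrak m^{m-r}I^r$. ∎

## 6. Proof of Theorem B

As in [HS], we delete a point $Q$ from a set with a Cayley–Bacharach property, and detect non-containment by evaluating at $Q$. Our sets are zero loci of sections of a vector bundle, a classical source of that property [GH].

Define a bundle $\mathcal F$ of rank $N$ on $\mathbb P^N$ by
$$0\to\mathcal F\to\mathcal O^{\oplus(N+1)}\xrightarrow{(x_0^{N+1},\dots,x_N^{N+1})}\mathcal O(N+1)\to0.$$
Then $\det\mathcal F=\mathcal O(-N-1)$, and $\mathcal F^\vee$ is globally generated.

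For $j\ge1$ there is an exact sequence
$$0\to S^j\mathcal F\to S^j(\mathcal O^{\oplus(N+1)})\to S^{j-1}(\mathcal O^{\oplus(N+1)})\otimes\mathcal O(N+1)\to0.$$
In a local splitting, the last map is a partial derivative. Exactness therefore follows from $\operatorname{char}K=0$. Since $H^{N-1}(\mathcal O(1))=0$ and $H^N(\mathcal O(-N))=0$, we obtain
$$H^N\big(S^j\mathcal F\otimes\mathcal O(-N)\big)=0.\tag{9}$$

By Serre vanishing, we can choose $b\ge1$ such that
$$H^i\big(\textstyle\bigwedge^u\mathcal F\otimes S^j\mathcal F\otimes\mathcal O(t)\big)=0\qquad(i>0,\ \ 0\le u\le N,\ \ 0\le j\le Nr_0,\ \ t\ge b).\tag{10}$$

Put $\mathcal E=\mathcal F(-b)$. By Bertini's theorem, a general section of the globally generated bundle $\mathcal E^\vee$ has a finite reduced zero scheme $W$. Its ideal sheaf has the Koszul resolution
$$0\to\textstyle\bigwedge^N\mathcal E\to\cdots\to\bigwedge^2\mathcal E\to\mathcal E\to\mathcal I_W\to0.\tag{11}$$

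**Choice of the set.** Twist (11) by $\mathcal O(Nb)$. By (10), the terms $(\bigwedge^u\mathcal E)(Nb)$ with $u<N$ have no higher cohomology. The term with $u=N$ is $\mathcal O(-N-1)$. Thus
$$H^1(\mathcal I_W(Nb))\cong H^N(\mathcal O(-N-1))\ne0.$$

So the evaluations at the points of $W$ are linearly dependent on forms of degree $Nb$. Choose a point $Q\in W$ that occurs in a dependence. Let $I$ be the ideal of $W\setminus\{Q\}$.

Every form in $I$ of degree $Nb$ vanishes at $Q$, and hence so does every form in $I$ of smaller degree. Consequently,
$$\text{every form in } I^r \text{ of degree less than } r(Nb+1)\text{ vanishes at } Q.\tag{12}$$

**A form in the symbolic power.** Let $2\le r\le r_0$. Put $m=Nr-N+1$ and $D=Nrb+1$. For $1\le u\le N$ and $0\le j\le m-1$,
$$\textstyle\bigwedge^u\mathcal E\otimes S^j\mathcal E\otimes\mathcal O(D)=\bigwedge^u\mathcal F\otimes S^j\mathcal F\otimes\mathcal O\big((Nr-u-j)b+1\big).$$

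The group $H^u$ of this bundle vanishes. If $u+j<Nr$, this follows from (10). Otherwise $(u,j)=(N,m-1)$, the bundle is $S^{m-1}\mathcal F\otimes\mathcal O(-N)$, and (9) applies.

Tensoring (11) with $S^j\mathcal E\otimes\mathcal O(D)$ now gives
$$H^1\big(\mathcal I_W\otimes S^j\mathcal E\otimes\mathcal O(D)\big)=0\qquad(0\le j<m).$$
So every section of $S^j\mathcal E\otimes\mathcal O(D)$ over $W$ extends to $\mathbb P^N$. The natural map $S^j\mathcal E\to\mathcal I_W^j$ induces an isomorphism $S^j\mathcal E|_W\cong\mathcal I_W^j/\mathcal I_W^{j+1}$. Hence
$$H^0\big(\mathcal I_W^j(D)\big)\to H^0\big((\mathcal I_W^j/\mathcal I_W^{j+1})(D)\big)$$
is surjective for every $j<m$.

It follows that forms of degree $D$ surject onto $H^0\big((\mathcal O/\mathcal I_W^m)(D)\big)$. In particular, some form $F$ of degree $D$ vanishes to order at least $m$ on $W\setminus\{Q\}$ and has $F(Q)\ne0$.

Thus $F\in I^{(m)}$. Since $D=Nrb+1<r(Nb+1)$, (12) shows that $F\notin I^r$. ∎

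## 7. Proof of Theorem C

Let the omitted point be $Q=(1:0:\dots:0)$.

Let $G\in I$ be a form of degree $N(q-1)$. Each of its monomials has some exponent smaller than $q-1$, so
$$\sum_{v\in\mathbb F_q^{N+1}}G(v)=0.$$
Only the nonzero multiples of $(1,0,\dots,0)$ can contribute, and their total contribution is $-G(1,0,\dots,0)$. So $G(Q)=0$. Multiplying by powers of $x_0$ gives the same conclusion in smaller degrees.

Therefore a form in $\mathfrak m^{(r-1)(N-1)}I^r$ that does not vanish at $Q$ has degree at least
$$(r-1)(N-1)+r\big(N(q-1)+1\big)=Nqr-N+1.\tag{13}$$

Now let
$$F=\prod_{a\in\mathbb F_q^N}(x_0+a_1x_1+\dots+a_Nx_N).$$
This form has degree $q^N$ and does not vanish at $Q$. It has multiplicity $q^{N-1}$ at every other $\mathbb F_q$-point.

Take any positive integer $t\equiv1\pmod N$, and put $r=\lceil tq^{N-1}/N\rceil$. Since $N$ is not a power of $p$, it does not divide $tq^{N-1}$. Hence
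$$Nr-N+1\le tq^{N-1}\le Nr-1.$$
The first inequality gives $F^t\in I^{(Nr-N+1)}$. The second gives
$$\deg F^t\le Nqr-q<Nqr-N+1.$$
By (13), $F^t\notin\mathfrak m^{(r-1)(N-1)}I^r$. As $t$ grows, this gives infinitely many values of $r$. ∎

**Remark.** Conjecture 1.2 of [BGHN] is stated for radical ideals over an arbitrary field. Over an imperfect field its first part fails as well.

Over $\mathbb F_2(a,b)$, let $I$ be the height three prime of the closed point $(1:\sqrt a:\sqrt b:\sqrt{ab})$. It contains no linear form. The quadric $f=x_3^2+ax_2^2+bx_1^2+abx_0^2$ satisfies
$$x_0^2f=(x_0x_3+x_1x_2)^2+(x_1^2+ax_0^2)(x_2^2+bx_0^2),$$
so $f\in I^{(2)}$. Hence $\alpha(I^{(3r)})\le3r+1<4r=\alpha(\mathfrak m^{2r}I^r)$ for every $r\ge2$.
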